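# Broadcast Channels with Confidential Messages Have No Finite-Letter Capacity Formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the discrete memoryless broadcast channel with two confidential messages, for which Xu, Cao and Chen gave inner and outer bounds on the rate equivocation region. We show that neither bound is tight under perfect secrecy. For every $k$, the $(k+1)$-letter extension of the inner bound achieves, on some channel, a perfectly secret rate pair that all shorter extensions miss. The alphabets do not depend on $k$. We then show that no other formula of the usual kind can close the gap. As a function of the channel, the secrecy capacity region is not definable in any o-minimal structure. Hence neither it nor the rate equivocation region has a finite-letter characterization with bounded auxiliary alphabets. All proofs are analytic.

## I. Introduction

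Information theoretic secrecy began with Shannon [1]. Wyner [2] showed that channel noise can take the place of a key, and Csiszár and Körner [3] found a single-letter formula for the broadcast channel with one confidential message.

With two messages, each to be hidden from the other receiver, the problem has remained open. Liu, Marić, Spasojević and Yates [4] gave a double-binning inner bound and an outer bound for perfect secrecy. Xu, Cao and Chen [5] extended both to the rate equivocation region with a common message. Double binning is optimal for less noisy and semi-deterministic channels [5] and for Gaussian vector channels [6]. It is natural to ask whether it is always optimal and, if not, which formula should replace it.

We answer both questions. Double binning is not optimal, nor is its extension to any fixed number of letters (Theorem 1). No finite-letter formula can replace it (Theorem 2). We also prove a converse that is strictly stronger than the outer bound of [5] on an explicit channel (Theorem 3).

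The gain comes from reusing artificial noise across channel uses. In our channels, a near-optimal code must pair each noise bit that protects message 2 with an essentially identical bit that protects message 1. The pairs link the channel uses into chains. As a channel parameter approaches a critical value, the best chain length passes through infinitely many integers. A finite-letter formula can have only finitely many such transitions.

Section II gives the model and earlier results. Section III treats the inner bounds and the impossibility theorem, and Section IV treats outer bounds. Section V concludes. The longer proofs are in the appendices.

## II. Problem Formulation and Previous Results

### A. Problem Statement

We use the model of [5]. A memoryless channel $\mathcal K$ has input $X$ and outputs $Y_1,Y_2$, all on finite alphabets. A stochastic encoder sends independent uniform messages $W_0,W_1,W_2$, and receiver $j$ decodes $(W_0,W_j)$. The *rate equivocation region* is the closure of the set of $(R_0,R_1,R_2,R_{e1},R_{e2})$ attainable with vanishing error probability and
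$$\liminf \tfrac1nH(W_1|Y_2^n)\ge R_{e1},\qquad \liminf \tfrac1nH(W_2|Y_1^n)\ge R_{e2}.$$
The *secrecy capacity region* $\mathcal C_s(\mathcal K)$ is the slice $R_0=0$, $R_{ej}=R_j$. For positive weights with $\lambda_1+\lambda_2=1$, let $C_\lambda$ be the maximum of $\lambda_1R_1+\lambda_2R_2$ over $\mathcal C_s$.

Logarithms are natural and $\ell=\ln2$. We write $h(s)$ for the entropy of a $\pm1$ variable with mean $s$.

*Definition 1:* Fix the channel alphabets. A *finite-letter formula* describes a rate region, for all channels on these alphabets, using

- a fixed number of channel uses;
- finitely many auxiliary variables on alphabets of fixed size;
- polynomial equalities and inequalities in the rates, probabilities and entropies;
- finitely many logical connectives, quantifiers over distributions or real numbers, closures and convex hulls.

A structure on the ordered real field is *o-minimal* if every subset of $\mathbb R$ that is first-order definable in it, with real parameters, is a finite union of points and intervals. By Wilkie's theorem [7], the real field with the exponential function is o-minimal. Every finite-letter formula defines a set in this structure.

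### B. Related Work

Let $J_0=\min\{I(U;Y_1),I(U;Y_2)\}$. Both bounds below are unions of nonnegative quintuples over $(U,V_1,V_2)\to X\to(Y_1,Y_2)$, and both include the constraints
$$R_{ej}\le R_j,\qquad R_0\le J_0,\qquad R_0+R_j\le J_0+I(V_j;Y_j|U),\qquad j=1,2.$$
Each further constraint is imposed also with the indices 1 and 2 exchanged.

**Proposition 1** ([5, Theorem 1]). *An inner bound $\mathcal R_I$ is given by the further constraints*
$$R_0+R_1+R_2\le J_0+I(V_1;Y_1|U)+I(V_2;Y_2|U)-I(V_1;V_2|U),$$
$$R_{e1}\le I(V_1;Y_1|U)-I(V_1;Y_2,V_2|U).$$

Our proofs need achievability only in the perfect-secrecy case, which is [4, Theorem 4].

**Proposition 2** ([5, Theorem 2]). *An outer bound $\mathcal R_O$ is given by independent $V_1,V_2$ and the further constraints*
$$R_0+R_1+R_2\le J_0+I(V_1;Y_1|U)+I(V_2;Y_2|V_1,U),$$
$$R_{e1}\le\min\{I(V_1;Y_1|U)-I(V_1;Y_2|U),\ I(V_1;Y_1|V_2,U)-I(V_1;Y_2|V_2,U)\}.$$

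This is the smallest of the three outer bounds in [5].

Let $\mathcal R_I^{(n)}$ be the inner bound for $n$ uses of the channel, scaled by $1/n$. For finite-valued $(V_1,V_2)\to X^n\to(Y_1^n,Y_2^n)$, put
$$r_1=I(V_1;Y_1^n)-I(V_1;Y_2^n,V_2),\qquad r_2=I(V_2;Y_2^n)-I(V_2;Y_1^n,V_1).$$
We call $(\lambda_1r_1+\lambda_2r_2)/n$ the *value* of the triple $(V_1,V_2,X^n)$. For $k\le\infty$, let $\Phi_k$ be the supremum of the values over all finite $n\le k$.

**Lemma 1.**

(a) *If $r_1,r_2\ge0$, then $(r_1,r_2)/n$ is a perfect-secrecy point of $\mathcal R_I^{(n)}$.*

(b) *If $n\le k$, then $\lambda_1R_{e1}+\lambda_2R_{e2}\le\Phi_k$ on $\mathcal R_I^{(n)}$.*

(c) $C_\lambda\le\Phi_\infty$.

*Proof:* For (a), take $U$ constant. For (b), condition on $U$. For (c), take $V_j=W_j$. Fano's inequality gives $H(W_1|Y_2^n)\le r_1+o(n)$, and likewise for user 2. ∎

Goldfeld, Kramer and Permuter [8] extended the bounds to leakage constraints. Belzig, Ghosal, Salek and Smith [9] proved a regularized formula for $\mathcal C_s$ and cardinality bounds for double binning. Both works retain the inner bound of [4] under perfect secrecy.

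The closest result to Theorem 1 is by Huang, Liu and Liu [10]. By a computer-assisted two-letter example, they showed that Marton's region is suboptimal. This shows that $\mathcal R_I$ is not tight when no secrecy is required. It does not address perfect secrecy, longer extensions or other formulas. Two-letter gains on products of erasure channels were found earlier, for three receivers, by Nair and Yazdanpanah [11].

The general question behind Theorem 2 was raised by Körner [12]. Negative answers are known for channels with memory [13], [14] and for correlation-assisted identification [15]. Semialgebraicity has been studied as an obstruction for entropy regions [16]. Li [17] obtains single-letter descriptions in a much broader sense, with unbounded auxiliary alphabets. We know of no earlier result like Theorem 2 for message transmission over a memoryless channel.

Three ideas in the proofs are borrowed. Conditioning on a random sample of coordinates is the pinning method [18]. The matching argument is in the spirit of the dictatorship theorem of [19]. The insertion argument for chains comes from the theory of the Frenkel–Kontorova model [20].

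## III. Achievable Regions and Finite-Letter Formulas

The following theorems hold for one fixed choice of alphabets, with $|\mathcal X|=2^{30}$.

**Theorem 1.** *For every $k\ge1$ there is a channel for which $\mathcal R_I^{(k+1)}$ contains a perfect-secrecy point outside the closed convex hull of $\mathcal R_I^{(1)}\cup\dots\cup\mathcal R_I^{(k)}$.*

**Theorem 2.** *The set $\{(\mathcal K,R_1,R_2):(R_1,R_2)\in\mathcal C_s(\mathcal K)\}$ is not definable in any o-minimal structure on the real field. In particular, neither the secrecy capacity region nor the rate equivocation region has a finite-letter formula.*

### A. The channels

Let $0<d\le1/40$, $0\le\eta\le d^5$ and $|\theta|\le1$. Set
$$\lambda_2=\frac d4,\quad\lambda_1=1-\lambda_2,\quad x=d^2,\quad y=1-d-\eta,\quad \omega=\frac dy,\quad g=\omega x+\frac\eta{\lambda_2}.$$

A *cell* has inputs $A,B,S_1,S_2\in\{\pm1\}$ and $Q_1,Q_2\in\{\pm1\}^5$. Receiver $j$ observes $(Q_j,O_j,D_j)$, where

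- $O_1=S_1\cdot B$ with probability $d$, and $O_1=S_1$ otherwise;
- $O_2=S_2\cdot A$ with probability $x$, and $O_2=S_2$ otherwise;
- $D_1=A$ with probability $x$, $D_1=A\cdot Q_{2,J}$ with probability $g$, and $D_1$ is erased otherwise;
- $D_2=B$ with probability $y$, and $D_2=B\cdot Q_{1,J}$ otherwise.

The index $J$ is uniform on $\{1,\dots,5\}$. All these random choices are independent of each other and of the input. Each receiver is told the choices that concern its own output. Entropies are always conditioned on these choices.

One use of the channel $\mathcal K_{d,\eta,\theta}$ consists of two cells and two more input bits, $Z\in\{0,1\}$ and $S_0\in\{\pm1\}$. Write $A,B$ and $A',B'$ for the corresponding bits of the two cells. Both receivers see $Z$. Receiver 1 also sees $S_0\cdot\zeta$, where the $\pm1$ noise $\zeta$ has conditional mean $\frac12+2\eta f(X)/\ln3$, with
$$f(X)=2\kappa(A+A'+B+B')-\kappa\,B\cdot B'-\kappa(1-Z)\,A\cdot A'+\theta Z,\qquad\kappa=10^{-8}.$$
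Since $h'(1/2)=-\frac12\ln3$,
$$H(\zeta|X)=h(1/2)-\eta\,\mathsf Ef(X)+O(\eta^2).\tag{1}$$

The baseline value is
$$c=2\ell\,[\lambda_1(5+y)+\lambda_2(6-g)]+\lambda_1[\ell-h(1/2)].$$
Both $c$ and the transition probabilities are rational functions of $(d,\eta,\theta)$.

The bits $A$ and $B$ serve as artificial noise. At $\eta=0$, every way of pairing the $A$-bits with identical $B$-bits attains $c$, whatever their biases. The parameter $\eta$ breaks this tie.

### B. The first-order term

Define
$$\phi(u)=2h(u)+4\kappa u,\qquad \mu=\max_{0\le u\le1}[\phi(u)-\kappa u^2],$$
$$\sigma_m=\max_{u\in[0,1]^{2m}}\Big[\sum_{l=1}^{2m}\phi(u_l)-\kappa\sum_{l=1}^{2m-1}u_lu_{l+1}\Big]-2m\mu,\tag{2}$$
$$\Gamma_k(\theta)=2\mu+\max\Big\{0,\ \sup_{m\le k}\frac{\sigma_m+\theta}m\Big\}.$$

**Lemma 2.**

(a) *With cyclic indices, $\sum_{l=1}^{2m}[\phi(u_l)-\kappa u_lu_{l+1}]\le2m\mu$ on $[0,1]^{2m}$.*

(b) $0<\sigma_1<\sigma_2<\dots\le\kappa$.

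*Proof:* See Appendix A.

**Proposition 3.** *There is an absolute constant $C$ such that the following hold for $\mathcal K_{d,\eta,\theta}$.*

(a) *For every $m$, some $m$-letter triple has $r_1,r_2\ge0$ and value at least*
$$c+\eta\Big(2\mu+\frac{\sigma_m+\theta}m-Cd\Big)-C\eta^2.$$
*Some one-letter triple has $r_1,r_2\ge0$ and value at least $c+\eta(2\mu-Cd)-C\eta^2$.*

(b) *For every $k\le\infty$,*
$$\limsup_{\eta\to0}\frac{\Phi_k-c}\eta\le\Gamma_k(\theta)+Cd.$$

*Proof:* See Appendices B and D.

### C. Proofs of the theorems

*Proof of Theorem 1:* By Lemma 2, we can choose $\theta\in(-\sigma_{k+1},-\sigma_k)$. Then $\Gamma_k(\theta)=2\mu$. Choose $d$ with $2Cd<(\sigma_{k+1}+\theta)/(k+1)$. For small $\eta>0$, Proposition 3 gives a $(k+1)$-letter triple with $r_1,r_2\ge0$ whose value exceeds $\Phi_k$. Now apply Lemma 1(a) and (b). ∎

*Proof of Theorem 2:* Lemma 1 and Proposition 3 give
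$$\Gamma_\infty(\theta)=\lim_{d\to0}\ \limsup_{\eta\to0}\ \frac{C_\lambda(\mathcal K_{d,\eta,\theta})-c}{\eta}.\tag{3}$$
Suppose that the set in the theorem is definable. Suprema, limits and derivatives have first-order definitions. Hence $\Gamma_\infty$ is definable on $(-1,1)$, and so is the set of values of its derivative.

Let $\sigma_\infty=\lim_m\sigma_m$. For $\theta\le-\sigma_\infty$, the function $\Gamma_\infty$ is constant. For $\theta>-\sigma_\infty$, it is locally a maximum of finitely many affine functions with slopes $1/m$.

Since $\sigma_m<\sigma_\infty$, each fixed $m$ has $\sigma_m+\theta<0$ once $\theta$ is close enough to $-\sigma_\infty$. So the maximizing $m$ tends to infinity as $\theta\downarrow-\sigma_\infty$. The derivative therefore takes a countably infinite set of values. Such a set is not a finite union of points and intervals, a contradiction.

Finally, a finite-letter formula for the rate equivocation region would give one for its slice $\mathcal C_s$. ∎

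*Remark 1:* The number of letters and the auxiliary cardinalities in Definition 1 may depend on the channel alphabets in any way. Theorem 2 shows that every inner or outer bound of this form is loose on some channel $\mathcal K_{d,\eta,\theta}$.

## IV. Outer Bounds

Consider $n$ channel uses, hence $N=2n$ cells, with noise bits $A_1,\dots,A_N$ and $B_1,\dots,B_N$. Let $A[p]$ be the sample that retains each $A_i$ independently with probability $p$, and define $B[q]$ likewise, independently. Put
$$F(p,q)=\tfrac1NH(A[p],B[q]\mid V_2),\qquad \Omega=(V_2,A[p],B[q]).$$
Differentiating this polynomial gives
$$\begin{aligned}
(1-p)\,\partial_pF&=\tfrac1N\textstyle\sum_iH(A_i|\Omega),\\
(1-p)^2\,\partial_p^2F&=-\tfrac1N\textstyle\sum_{i\ne i'}I(A_i;A_{i'}|\Omega),\\
(1-p)(1-q)\,\partial_p\partial_qF&=-\tfrac1N\textstyle\sum_{i,j}I(A_i;B_j|\Omega),
\end{aligned}\tag{4}$$
and the analogous identities in $q$. Thus $F$ is nondecreasing, concave and $\ell$-Lipschitz in each variable. The same holds under any other conditioning.

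Let $x'=(1+\omega)x$ and $y'=y+d=1-\eta$, so that $y=\omega d+(1-\omega)y'$. By concavity and monotonicity, the following four gaps are nonnegative:
$$\begin{aligned}
\gamma_1&=F(x,d)+F(x,y)-F(x,0)-F(x,y'),\\
\gamma_2&=F(x,y)-F(0,y)-[F(x',y)-F(x,y)]/\omega,\\
\gamma_3&=F(x',y)-\omega F(x',d)-(1-\omega)F(x',y'),\\
\gamma_4&=F(x',y')-F(x,y').
\end{aligned}$$
Define also two slopes, both in $[0,\ell]$:
$$\alpha=\frac{F(x',d)-F(x,d)}{\omega x},\qquad\beta=\frac{F(x,y')-F(x,0)}{y'}.$$

**Lemma 3.** *For every $n$-letter triple there is another one, with $Z^n$ deterministic, such that the value of the first is at most*
$$c-\frac d2\sum_{i=1}^4\gamma_i+\eta\Big[2(\alpha+\beta)+\frac{\lambda_1}n\sum_{t=1}^n\mathsf Ef(X_t)\Big]+O(\eta^2),\tag{5}$$
*evaluated at the second. The implied constant is absolute.*

*Proof:* See Appendix C.

**Theorem 3.** *For the channel $\mathcal K_{d,0,\theta}$, let $R_1^*=2\ell(6-d)+\ell-h(1/2)$. Then*
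$$\max\{R_2:(R_1^*,R_2)\in\mathcal C_s\}=2\ell(6-g).$$
*The outer bound $\mathcal R_O$ contains the perfect-secrecy point $(R_1^*,2\ell(7-d-g))$. It therefore overestimates $R_2$ by at least $2(1-d)$ bits.*

*Proof:* Lemmas 1 and 3 give $C_\lambda\le c$. The pair $(R_1^*,2\ell(6-g))$ has weighted sum $c$, and it is achieved by the triples of Appendix B with $\eta=0$. This proves the first claim.

For the second, let $U$, $Z$ and the $A$-bits be constant, and let all other input bits be independent and uniform. Let $V_1$ consist of $S_0$ and all $S_1,Q_1$. Let $V_2$ consist of all $S_2,Q_2,B$. Then
$$\begin{aligned}
I(V_1;Y_1)&=R_1^*, & I(V_1;Y_2)&=0,\\
I(V_1;Y_1|V_2)&=R_1^*+2\ell d, & I(V_1;Y_2|V_2)&=2\ell d,\\
I(V_2;Y_2)&=2\ell(7-d), & I(V_2;Y_1)&=2\ell g,\\
I(V_2;Y_2|V_1)&=14\ell, & I(V_2;Y_1|V_1)&=2\ell(g+d).
\end{aligned}$$
The stated point satisfies every constraint of Proposition 2. ∎

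## V. Conclusion

For two confidential messages, double binning can be strictly improved at every block length, and the capacity region has no finite-letter formula.

Three questions remain open here. The channel in Theorem 1 depends on $k$, and we have not shown that one channel defeats every $k$. Theorem 2 does not decide whether the region can be approximated by an algorithm with a guaranteed error. Finally, the construction relies on secrecy, so it does not settle whether the ordinary broadcast channel has a finite-letter formula.

## Appendix A: Proof of Lemma 2

Since $\phi''\le-2$, the cyclic sum is concave. Averaging over rotations shows that a constant vector maximizes it, which proves (a).

We have $\phi'(0)=4\kappa$ and $\phi'(1)=-\infty$. So the maximizer $u_*$ in the definition of $\mu$ lies in $(0,1)$ and satisfies $\phi'(u_*)=2\kappa u_*$. Taking all $u_l=u_*$ gives $\sigma_m>0$. Closing the path into a cycle and using (a) gives $\sigma_m\le\kappa$.

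Every maximizer in (2) is interior for the same reason. With $u_0=u_{2m+1}=0$, it satisfies
$$\phi'(u_l)=\kappa(u_{l-1}+u_{l+1}),\qquad 1\le l\le 2m.\tag{6}$$
Take a maximizer and put $z_l=u_l-u_*$. The $2m+1$ numbers $z_lz_{l+1}$, for $0\le l\le2m$, have product $u_*^2\prod_{l=1}^{2m}z_l^2\ge0$. Their count is odd, so one of them is nonnegative.

Insert two entries equal to $u_*$ between those positions $l$ and $l+1$. The objective increases by $2\mu+\kappa z_lz_{l+1}\ge2\mu$. Hence $\sigma_{m+1}\ge\sigma_m$.

If equality held, the new vector would be a maximizer with two consecutive entries equal to $u_*$. The recursion (6) would then force $u_0=u_*$, which is false. ∎

## Appendix B: Proof of Proposition 3(a)

Let $\xi_1,\dots,\xi_{2m}$ be independent $\pm1$ variables whose means $u_l$ attain (2). In channel use $t=1,\dots,m$, set
$$(B,B')=(\xi_{2t-1},\xi_{2t}),\qquad(A,A')=(\xi_{2t},\xi_{2t+1}),$$
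where $\xi_{2m+1}=\xi_1$. Set $Z=1$ in use $m$ and $Z=0$ in the others. Let the remaining input bits be independent and uniform. Let $V_1$ consist of all $S_0,S_1,Q_1$, and let $V_2$ consist of all $S_2,Q_2$.

Each $\xi_l$ occurs once as an $A$-bit and once as a $B$-bit. Therefore
$$F(p,q)=\bar h\,(p+q-pq),\qquad \bar h=\tfrac1N\textstyle\sum_lh(u_l).$$

First omit the output $S_0\cdot\zeta$. A noise bit multiplied by an unknown uniform bit is uniform and independent of the other observed bits. Hence
$$\begin{aligned}
r_1/N&=\ell(5+y)+F(x,0)-F(x,d)-F(x,y)+F(x,1)\\
&=\ell(5+y)+\eta\bar h(1-x),\\
r_2/N&=\ell(6-g)+F(0,y)-F(x,y)-F(x,d)+F(x+g,d)\\
&=\ell(6-g)+\eta\bar h\big[(1-d)/\lambda_2-x(1-\omega)\big].
\end{aligned}$$

Now restore that output. We have $I(X^m;\zeta^m)=O(m\eta^2)$. So $r_2$ changes by $O(m\eta^2)$, and $r_1$ increases by $m\ell-H(\zeta^m|X^m)+O(m\eta^2)$. Both rates are positive. By (1), the value is
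$$c+\frac\eta m\Big[2\sum_lh(u_l)+\sum_t\mathsf Ef(X_t)\Big]+O(d\eta+\eta^2).$$
The bracket equals $2m\mu+\sigma_m+\theta$.

For the one-letter claim, take $m=1$, $Z=0$ and $u_1=u_2=u_*$. The bracket then equals $2\mu$. ∎

## Appendix C: Proof of Lemma 3

**1) Simplifications.** Removing the outputs $S_0\cdot\zeta$ cannot decrease $r_2$, and it decreases $r_1$ by at most $n\ell-H(\zeta^n|X^n)$. By (1), this accounts for the last term of $c$, the term in $f$, and the $O(\eta^2)$ in (5).

Both receivers see $Z^n$, so the resulting bound is an average over $Z^n$. Condition on its best value.

From now on, a symbol such as $Q_1$ or $Y_1$ denotes the whole block. Since
$$r_1=H(V_1|Y_2,V_2)-H(V_1|Y_1)$$
and receiver 1 sees $Q_1$, adding $Q_1$ to $V_1$ does not decrease $r_1$. It leaves $r_2$ unchanged. So assume that $V_j$ contains $Q_j$ for $j=1,2$. This is the second triple of the lemma.

Now $\lambda_1r_1+\lambda_2r_2=G_1+G_2$, where
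$$G_1=\lambda_1H(Y_1)-H(Y_1,V_1)+\lambda_2H(Y_1,V_1,V_2)$$
and $G_2$ is obtained by exchanging the indices.

**2) Removing the masks.** We use a comparison principle. Suppose one random observation of a cell has at least the entropy of another, for every input distribution. Then the same holds for $N$ cells, jointly with any variable $\Xi$, provided the random choices are independent of $\Xi$ and the inputs. To see this, replace one cell at a time while conditioning on the rest.

In one cell, $H(S_1\cdot B)+H(S_1)\ge H(B)$. So $O_1$ has at least the entropy of independent samples of $B$ and $S_1$ at rates $d$ and $1-2d$. The comparison principle and concavity in the sampling rate give
$$H(O_1,\Xi)\ge H(B[d],\Xi)+(1-2d)H(S_1|B[d],\Xi).$$
Also $H(O_1,\Xi')\le H(B[d],\Xi')+H(S_1|B[d],\Xi')$. Take $\Xi=(D_1,V_1)$ and $\Xi'=(\Xi,V_2)$. Since $\lambda_2\le1-2d$, we obtain
$$-H(Y_1,V_1)+\lambda_2H(Y_1,V_1,V_2)\le-H(D_1,B[d],V_1)+\lambda_2H(A[x+g],B[d],V_1,V_2).$$

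Next, $H(A)+H(A\cdot Q_{2,J})\ge H(A,Q_{2,J})$ in one cell. So $D_1$ has at least the entropy of the observation that shows $(A,Q_{2,J})$ with probability $g$ and $A$ alone with probability $x-g$.

This observation consists of $T=A[x]$ and a sample of the bits of $Q_2$, with expected size $Ng$. Given the positions in $T$, each bit of $Q_2$ is sampled with probability at most $g/(5x)$. Put
$$\Delta_2=5N\ell-H(Q_2|T,B[d],V_1).$$
By the chain rule, $\Delta_2$ is a sum of nonnegative entropy deficits, one for each bit given all earlier bits. A sampled bit has no larger deficit given only the earlier sampled bits. Therefore
$$H(D_1,B[d],V_1)\ge H(T,B[d],V_1)+Ng\ell-\frac g{5x}\Delta_2.$$
Finally, $H(Y_1)\le H(Q_1,T)+N\ell(1+g)$.

The same steps apply to $G_2$, because $\lambda_1\le1-2x$ and $1-y\le y$. With $\Delta_1=5N\ell-H(Q_1|T,B[y],V_2)$, the result is
$$G_1+G_2\le N\ell[\lambda_1y+\lambda_2(1-g)]+\lambda_1\rho_1+\lambda_2\rho_2+\frac{1-y}{5y}\Delta_1+\frac g{5x}\Delta_2,\tag{7}$$
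where
$$\begin{aligned}
\rho_1&=H(Q_1,T)-H(T,B[d],V_1)-H(T,B[y],V_2)+H(T,B,V_1,V_2),\\
\rho_2&=H(Q_2,B[y])-H(T,B[d],V_1)-H(T,B[y],V_2)+H(A[x+g],B[d],V_1,V_2).
\end{aligned}$$
Each entropy depends only on the law of its own samples. We may thus take $T\subseteq A[x+g]$, and take $B[d]$ and $B[y]$ on disjoint positions.

**3) The term $\rho_1$.** Let $I_1=I(V_1,B[d];B[y],V_2|T,Q_1)$. The chain rule gives
$$\rho_1=5N\ell-\Delta_1-I_1+H(B|T,B[d],B[y],V_1,V_2).$$
The last term is at most $N[F(x,1)-F(x,y')]$, which is at most $N\eta\beta$ by concavity. Hence
$$\rho_1\le5N\ell-\Delta_1-I_1+N\eta\beta.\tag{8}$$
Put $\Sigma=I(B[d];B[y],V_2|T)$. Then
$$N\gamma_1=I(B[d];B[y]\mid T,V_2)\le\Sigma\le I(Q_1;B[y],V_2|T)+I_1\le\Delta_1+I_1.\tag{9}$$

**4) The term $\rho_2$.** We have
$$\rho_2=H(V_2|T,B[d],V_1)-H(V_2|Q_2,B[y])+H(A[x+g]\mid T,B[d],V_1,V_2)-H(T|B[y],V_2).$$
The first two terms total at most
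$$5N\ell-\Delta_2+I(V_2;B[y]\mid T,Q_2)\le 5N\ell-\Delta_2+I(V_2;B[y]\mid T).$$
Concavity in the sampling rate gives
$$H(B[y]\mid T)\le\frac{H(B[d]\mid T)}\omega,\qquad H(B[y]\mid T,V_2)\ge\frac{H(B[d]\mid B[y],T,V_2)}\omega.$$
Hence $I(V_2;B[y]\mid T)\le\Sigma/\omega$.

The last two terms of $\rho_2$, divided by $N$, total at most
$$[F(x',d)-F(x,d)]-[F(x,y)-F(0,y)]+\eta\alpha/\lambda_2.$$
Let $\gamma_1'=F(x,y)-\omega F(x,d)-(1-\omega)F(x,y')$. Subtracting from $F(x,\cdot)$ its chord on $[0,y']$ shows that $\gamma_1'\le\gamma_1$. By direct expansion, the difference of the two brackets equals
$$-\gamma_2+[\gamma_1'-\gamma_3-(1-\omega)\gamma_4]/\omega.$$
Using $\omega\le1/2$ and (9), we obtain
$$\rho_2\le5N\ell-\Delta_2+\frac{2\Sigma}\omega-N(\gamma_2+\gamma_3+\gamma_4)+\frac{N\eta\alpha}{\lambda_2}.\tag{10}$$

**5) Summation.** The parameters satisfy
$$\lambda_1-\frac{1-y}{5y}\ge\frac34,\qquad\frac g{5x}\le\lambda_2,\qquad\frac{2\lambda_2}\omega\le\frac12.$$
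Insert (8) and (10) into (7), and use (9). This gives
$$\frac{G_1+G_2}N\le\ell[\lambda_1(5+y)+\lambda_2(6-g)]-\frac{\gamma_1}4-\lambda_2(\gamma_2+\gamma_3+\gamma_4)+\eta(\alpha+\beta).$$
Since $N=2n$ and $\lambda_2=d/4$, (5) follows. ∎

## Appendix D: Proof of Proposition 3(b)

Fix $d,\theta,k$. Take a sequence $\eta\to0$ and triples of lengths $n\le k$ that attain the upper limit, and apply Lemma 3 to each. The upper limit is bounded below by part (a), so (5) forces $\gamma_1,\dots,\gamma_4\to0$.

Below, $o(N)$ denotes a quantity whose ratio to $N$ tends to zero along the sequence. The lengths $n$ need not grow. Constants in $O(d)$ are absolute.

**1) The limit of $F$.** Pass to a subsequence along which $F$ converges uniformly to a function $F_*$, and $\alpha,\beta$ converge to $\alpha_*,\beta_*$. In the limit, $y=1-d$, $y'=1$ and $x'=x/(1-d)$.

A concave function that meets a chord at an interior point coincides with that chord. So the vanishing of $\gamma_1,\gamma_2,\gamma_3$ shows, respectively, that

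- $F_*(x,\cdot)$ is affine on $[0,1]$;
- $F_*(\cdot,y)$ is affine on $[0,x']$;
- $F_*(x',\cdot)$ is affine on $[d,1]$.

For $p\in[x,x']$, subtract from $F_*(p,\cdot)$ the linear interpolation in $p$ between $F_*(x,\cdot)$ and $F_*(x',\cdot)$. On $[d,1]$, the difference is concave and nonnegative, and it vanishes at $y$. Hence it is zero. Using also $\gamma_4\to0$, we obtain, on $[x,x']\times[d,1]$,
$$F_*(p,q)=F_*(x,1)-\beta_*(1-q)+\alpha_*\frac{(p-x)(1-q)}{1-d}.\tag{11}$$

**2) Random conditioning.** Draw $(p,q)$ from a fixed smooth density with compact support in $(x,x/(1-d))\times(d,2d)$, and include $(p,q)$ in $\Omega$. Under the conditional law given a value of $\Omega$, define

- $s_i$ and $t_j$, the means of $A_i$ and $B_j$;
- $I_{ij}=I(A_i;B_j)$;
- $D=\sum_{i\ne i'}I(A_i;A_{i'})+\sum_{j\ne j'}I(B_j;B_{j'})$.

Integration by parts shows that averages of derivatives of $F$ converge to the corresponding averages for $F_*$. By (11), $\partial_p^2F_*=\partial_q^2F_*=0$ and $\partial_pF_*=-(1-q)\partial_p\partial_qF_*$. So (4) yields
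$$\mathsf ED=o(N),\qquad\mathsf E\sum_{i,j}I_{ij}=\mathsf E\sum_ih(s_i)+o(N),\tag{12}$$
$$\frac1N\,\mathsf E\Big[\sum_ih(s_i)+\sum_jh(t_j)\Big]\to\alpha_*+\beta_*+O(d).\tag{13}$$

**3) Nearly deterministic bits.** Fix $\tau>0$, and call a bit *frozen* if its conditional variance is below $\tau$. We claim that the pairs containing a frozen bit contribute at most $C_d\,\delta(\tau)N$ to $\mathsf E\sum I_{ij}$. Here $C_d$ depends only on the chosen density, and $\delta(\tau)\to0$ as $\tau\to0$.

Let $\psi(t)=\sqrt{1-t^2}$. For $\varphi\in\{h,\psi\}$, put
$$\mathsf d_\varphi(t',t)=\int_t^{t'}(t'-u)\,(-\varphi''(u))\,du.$$
Here $-h''=(1-u^2)^{-1}$ and $-\psi''=(1-u^2)^{-3/2}$.

Take $0<u_0<t<1$. The part of $\mathsf d_h$ with $|u|\ge u_0$ is at most $\sqrt{1-u_0^2}\,\mathsf d_\psi$. The remaining part is at most $4/(1-u_0^2)$, and it is present only when $t'<u_0$. In that case
$$\mathsf d_\psi\ge\int_{u_0}^t(u-u_0)(1-u^2)^{-3/2}du,$$
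which tends to infinity as $t\to1$. Letting $t\to1$ and then $u_0\to1$, and using symmetry, we get $\mathsf d_h\le\delta(\tau)\mathsf d_\psi$ whenever $0<1-t^2<\tau$, with $\delta(\tau)\to0$.

Let $t_j'=\mathsf E[B_j|\Omega,A_i]$ and $J_{ij}=\psi(t_j)-\mathsf E[\psi(t_j')|\Omega]\ge0$. If $|t_j|=1$, then $I_{ij}=0$. Otherwise $I_{ij}$ and $J_{ij}$ are the conditional means of $\mathsf d_h(t_j',t_j)$ and $\mathsf d_\psi(t'_j,t_j)$. Thus $I_{ij}\le\delta(\tau)J_{ij}$ whenever $B_j$ is frozen.

The function $\Psi(p,q)=\frac1N\sum_j\mathsf E[\psi(t_j)|p,q]$ lies in $[0,1]$. As in (4),
$$-(1-p)\,\partial_p\Psi=\tfrac1N\textstyle\sum_{i,j}\mathsf E[J_{ij}|p,q].$$
Integration by parts bounds $\frac1N\mathsf E\sum J_{ij}$ by a constant depending only on the density. Frozen $A$-bits are treated in the same way, which proves the claim.

**4) An inequality for two bits.** Let $s_0=10^{-3}$ and
$$\Lambda(s,t)=h(s)-\big||s|-|t|\big|+2\cdot\mathbf 1\{\max(|s|,|t|)>s_0\}.$$
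Then $0\le\Lambda\le3$. We claim that nonconstant $\pm1$ variables $A,B$ with means $s,t$ and correlation coefficient $\rho$ satisfy
$$I(A;B)\le\rho^2\Lambda(s,t).\tag{14}$$

If the indicator equals 1, then $\Lambda\ge1$, and (14) follows from $I\le\chi^2=\rho^2$.

Otherwise $|s|,|t|\le s_0$. Let $\tilde A,\tilde B$ be independent standardized copies of $A,B$. Then
$$I(A;B)=\mathsf E\,\varphi(\rho\tilde A\tilde B),\qquad \varphi(z)=(1+z)\ln(1+z)-z=z^2\int_0^1\frac{1-u}{1+uz}\,du.$$
So $I/\rho^2$ is convex in $\rho$ for fixed $s,t$, and it suffices to check the two extreme values of $\rho$.

At the largest value, one outcome with $A\ne B$ has probability zero. The other has probability $\epsilon=|s-t|/2\le10^{-3}$. Hence
$$H(A|B)\ge\epsilon\ln\frac1{4\epsilon}\ge(5\ell+2)\epsilon,\qquad 1-\rho^2=\frac{4\epsilon}{(1+\max(s,t))(1-\min(s,t))}\le5\epsilon.$$
It follows that $I\le\rho^2h(s)-2\epsilon\le\rho^2(h(s)-|s-t|)$. At the smallest value, replace $B$ by $-B$. Since $|s\pm t|\ge\big||s|-|t|\big|$, this proves (14).

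**5) Matching.** For a value of $\Omega$, let $\nu$ be the number of the $2N$ means whose absolute value exceeds $s_0$. Let
$$M=\min_\pi\sum_i\big||s_i|-|t_{\pi(i)}|\big|,$$
where $\pi$ ranges over permutations. We show that
$$\mathsf EM\le2\,\mathsf E\nu+o(N).\tag{15}$$

Let $C_A$ and $C_B$ be the correlation matrices of the unfrozen $A$-bits and $B$-bits, and let $R$ be their cross-correlation matrix. Write $\|\cdot\|_r$ for Schatten norms. By Pinsker's inequality, the squared covariance of two $\pm1$ variables is at most twice their mutual information. So $\|C_A-\mathrm{Id}\|_2$ and $\|C_B-\mathrm{Id}\|_2$ are at most $e=\sqrt{2D}/\tau$.

The joint correlation matrix is positive semidefinite. Hence $R=C_A^{1/2}\Theta C_B^{1/2}$ for some $\Theta$ of operator norm at most 1.

For $v\ge0$, both $|\sqrt v-1|$ and $(\sqrt v-1)^2$ are at most $|v-1|$. Therefore
$$\|C_A^{1/2}-\mathrm{Id}\|_2\le e,\qquad \|C_A^{1/2}-\mathrm{Id}\|_4^2\le e,$$
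and likewise for $C_B$. Expanding the product and using Hölder's inequality gives $\|R-\Theta\|_2\le3e$. Consequently
$$\sum_{i,j}|R_{ij}^2-\Theta_{ij}^2|\le3e(3e+2\sqrt N),$$
whose expectation is $o(N)$ by (12).

The matrix $(\Theta_{ij}^2)$, padded with zeros to size $N\times N$, has row and column sums at most 1. It is thus dominated by a doubly stochastic matrix. Since $\Lambda\ge0$, Birkhoff's theorem gives
$$\sum_{i,j}\Theta_{ij}^2\Lambda(s_i,t_j)\le\max_\pi\sum_i\Lambda(s_i,t_{\pi(i)})\le\sum_ih(s_i)-M+2\nu.$$
Combining this with (12), (14) and Step 3 gives
$$\mathsf EM\le2\,\mathsf E\nu+C_d\,\delta(\tau)N+o(N).$$
Since $\tau$ is arbitrary, (15) follows.

**6) Reduction to chains.** Define
$$\mathcal E=\sum_ih(s_i)+\sum_jh(t_j)+\sum_{\text{channel uses}}\bar f,$$
where $\bar f$ is $f$ with each noise bit replaced by its conditional mean. The products in $f$ involve two $A$-bits or two $B$-bits. By Pinsker's inequality, the Cauchy–Schwarz inequality and (12), this replacement changes $\sum_t\mathsf Ef(X_t)$ by $o(N)$. In view of (5) and (13), it remains to prove
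$$\mathsf E\,\mathcal E\le n\Gamma_k(\theta)+o(N).\tag{16}$$

The derivative of $\bar f$ in each of its four means lies in $[\kappa,3\kappa]$. Fix $\Omega$ and a permutation $\pi$ attaining $M$, and make three changes.

1. Replace every mean by its absolute value. This does not decrease $\mathcal E$.
2. Lower every mean above $s_0/2$ to $s_0/2$. In that range, the derivative of $\mathcal E$ is at most $-s_0/2+3\kappa\le-s_0/4$. So $\mathcal E$ increases by at least $\nu s_0^2/8$, and the mismatch along $\pi$ does not increase.
3. Replace $s_i$ and $t_{\pi(i)}$ by their average, for every $i$. By concavity of $h$, this lowers $\mathcal E$ by at most $3\kappa M$.

Call the result $\mathcal E'$. Then $\mathcal E\le\mathcal E'+3\kappa M-\nu s_0^2/8$. Since $6\kappa\le s_0^2/8$, (15) gives $\mathsf E\,\mathcal E\le\mathsf E\,\mathcal E'+o(N)$.

Now form a multigraph whose vertices are the $N$ matched pairs, each labelled by its common mean $u$. Join two vertices when their $B$-bits belong to the same channel use. Also join them when their $A$-bits belong to the same channel use and $Z=0$ there. In $\mathcal E'$, a vertex contributes $\phi(u)$, an edge contributes $-\kappa uu'$, and a channel use with $Z=1$ contributes $\theta$.

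Each vertex meets exactly one $B$-edge and at most one $A$-edge. So every component is a cycle or a path on an even number $2m$ of vertices, with $m\le n\le k$. Each channel use with $Z=1$ creates two path ends. The number of paths therefore equals the number of such uses, and we assign one $\theta$ to each path.

By Lemma 2(a), a cycle contributes at most $2m\mu$. By (2), a path contributes at most $2m\mu+\sigma_m+\theta$. Both are at most $m\Gamma_k(\theta)$, and the values of $m$ sum to $n$. Thus $\mathcal E'\le n\Gamma_k(\theta)$, which proves (16). ∎
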